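\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Low temperature relaxation in non-integrable Ising chains\\ with short- and long-range exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the real time one-particle correlator of the order parameter in a class of non-integrable Ising chains in a strong transverse field. The error is exponentially small in the inverse temperature throughout the relaxation, and no semiclassical or kinetic hypothesis is made. The exchange may be short-ranged, or decay as $r^{-\alpha}$ with any $\alpha>2$. For short-range exchange and for $\alpha\ge3$, the scaling limit is the relaxation function proposed by Sachdev and Young. For $2<\alpha<3$ it is a new {\em complex} universal function: the line at the gap is narrowed, and shifted downward by a fraction of its width which depends only on $\alpha$.
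\end{abstract}
\maketitle

The shape of a quasiparticle line at non-zero temperature ($T$) is a basic observable of a gapped quantum magnet, but it is hard to compute with controlled errors. The relaxation time is exponentially large in $1/T$, and on that scale every order in the density of thermal excitations contributes. For the paramagnetic Ising chain with short-range exchange, Sachdev and Young~\cite{sy} argued semiclassically that the $T=0$ spin correlator is multiplied by
\begin{equation}
R(x,t)=\exp\left(-\int\frac{dq}{\pi}\,e^{-\epsilon_q/T}|x-v_qt|\right),
\label{syR}
\end{equation}
where $\epsilon_q$ is the quasiparticle energy and $v_q=d\epsilon_q/dq$. The relaxation time $\tau=(\pi/2T)e^{\Delta/T}$ then depends on the model only through the gap $\Delta=\epsilon_0$. Their method has been applied to other gapped chains~\cite{ds}, but exact work has relied on integrability. For the nearest neighbor chain and its continuum limit, (\ref{syR}) has been recovered from form factors~\cite{akt,ek} and extended to higher $T$~\cite{gfe,cddk}. Detailed asymptotics are also available for other solvable models~\cite{integ}. We know of no published proof of such a relaxation law in a non-integrable chain.

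In this paper we give one, for Ising chains in a sufficiently strong fixed field, and find a regime in which (\ref{syR}) fails. Our main results are Eqs.~(\ref{main}) and (\ref{scal}) below. The first expresses the width and shift of the line through the exact two-particle $S$-matrix. Its error is exponentially small, so it contains all corrections in powers of $T$. The second is its scaling limit. This agrees with (\ref{syR}) for short-range exchange, and for exchange $\sim r^{-\alpha}$ with $\alpha\ge3$. For $2<\alpha<3$ it is a different universal function, which to our knowledge has not appeared before.

That a dilute gas damps a line through the forward scattering amplitude is the idea of Baranger's impact theory~\cite{baranger}. The factor $|v_p-v_q|(1-S)$ which we find also occurs in the wave packet analysis of nonlinear response by Fava {\em et al.}~\cite{fava}. Our task is to derive it from the Hamiltonian on the time scale $\tau$, and to compute $S$. For $\alpha<3$ there is no general linear light cone~\cite{cone} with which to isolate a finite part of the chain. We use instead the rare empty regions of the thermal state.

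We consider
\begin{equation}
H_I=-\sum_{i<j}J_{|i-j|}\sigma^z_i\sigma^z_j-g\sum_i\sigma^x_i
\label{ham}
\end{equation}
on a ring of $L$ sites, with $\hbar=k_B=1$ and unit lattice spacing. The limit $L\to\infty$ is taken first. The exchange belongs to one of two classes, each with an exponent $z$:
\begin{align*}
\text{(S)}\quad& J_r\ge0,\quad J_1>0,\quad \textstyle\sum_r r^2J_r<\infty, && z=2;\\
\text{(P)}\quad& J_r=J_1r^{-\alpha},\quad 2<\alpha\le3, && z=\alpha-1.
\end{align*}
Power laws with $\alpha>3$ are in (S). The field exceeds a constant $g_0$ which depends only on the $J_r$, and is held fixed as $T\to0$. We shall see that there is a band of stable particles with $\epsilon_p=2g+O(1)$. Let $D(p)$ be its spectral weight in the $T=0$ correlator of $\sigma^z$, and put $\rho=\int dq\,e^{-\epsilon_q/T}/2\pi$.

Let $f(x)=\ell^{-1/2}e^{ipx}$ on a window of $\ell$ consecutive sites, and $\sigma[f]=\sum_xf(x)\sigma^z_x$. We take $\ell\simeq\rho^{-1-\delta}$ with a small $\delta>0$, so the window is much longer than the distance a particle travels before it relaxes. The dynamic structure factor ${\cal S}_p$ and the one-particle correlator are defined by
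\begin{equation}
\left\langle e^{iH_It}\sigma[f]^\dagger e^{-iH_It}\sigma[f]\right\rangle=\int e^{-i\omega t}{\cal S}_p(d\omega),
\qquad
C(p,t)=\int_{|\omega|\le3g}e^{-i\omega t}{\cal S}_p(d\omega).
\label{defC}
\end{equation}
The frequency restriction removes the multi-particle terms, which were also dropped in Ref.~\cite{sy}. In this language, (\ref{syR}) predicts $C(p,t)=D(p)e^{-i\epsilon_pt}R(v_pt,t)$.

Throughout, $a=(1+z)/2$, so that $1<a<z$. The letter $\gamma$ denotes positive exponents which depend only on $a$, and $c_0,c_1$ denote constants which depend only on the $J_r$. The constants hidden in $\lesssim$ and $O(\cdot)$ never depend on $T$, $L$, $p$ or $t$.

We begin by constructing {\em a basis in which the vacuum and the one- and two-particle sectors decouple}. Put $\sigma^x=1-2n$ and $\sigma^z=b+b^\dagger$, with hard-core bosons $b$ and $n=b^\dagger b$. Dropping constants, $H_I=2gN+V$ with $N=\sum_xn_x$. Every operator is a unique combination of monomials $m=b_A^\dagger b_B$, where $b_B=\prod_{x\in B}b_x$. We write $X=A\cup B$ for the support of $m$, and $q_m=|A|-|B|$; in the Hamiltonian $q_m$ is even. Call $m$ unwanted if $q_m\neq0$ and $\min(|A|,|B|)\le2$. Such a term has $|X|\le|q_m|+4\le3|q_m|$.

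We remove the unwanted terms from $V=\sum c_mm$ by a unitary flow~\cite{wegner}, with the generator ${\cal A}=\sum'{\rm sgn}(q_m)c_mm$ of Fischer, Duffe and Uhrig~\cite{fdu}:
\begin{equation}
dV/ds=-2g{\sum}'|q_m|c_mm+[{\cal A},V].
\label{flow}
\end{equation}
The prime restricts a sum to unwanted terms. Treat the exchange on each bond as an independent variable, and expand $c_m=\sum_Gc_{m,G}J^G$. Here $G$ is a connected graph of bonds, possibly repeated, which covers $X$, and $J^G$ is the product of its couplings. The flow is covariant under permutations of sites, so $c_{m,G}$ depends only on the isomorphism class of $(G,A,B)$.

To prove convergence we use a norm with a decreasing weight, as in the Cauchy--Kovalevskaya theorem. For arbitrary bond weights $\lambda_r\ge0$ define
\[
\|V\|_j=L^{-1}\sum_{m,G}|c_{m,G}|\,\lambda^G|X|^je^{\kappa|X|}.
\]
The equations are triangular in the number of bonds $|G|$, so we may truncate at any order and remove the truncation at the end. On one site, a product of two of $b,b^\dagger,n$ is zero, one of these, or $1-n$. Hence for $\kappa\ge1$ the expansion of $mm'$ has total weight at most $e^{\kappa(|X|+|X'|)}$. At most $|X||X'|$ translates of $m'$ overlap $m$. Therefore
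\[
\frac{d}{ds}\|V\|_1\le-\frac{2g}{3}\|{\cal A}\|_2+2\|{\cal A}\|_2\|V\|_1+\left(2\|{\cal A}\|_1+\frac{d\kappa}{ds}\right)\|V\|_2 .
\]
Choose $d\kappa/ds=-2\|{\cal A}\|_1$ and $\kappa(0)=3$. If $\|V\|_1\le g/6$ initially, the right side stays below $-g\|{\cal A}\|_2/3$. Thus $\int_0^\infty\|{\cal A}\|_2\,ds\le1/2$ and $\kappa\ge2$. The unitary transformation converges, and the limit has no unwanted terms. By homogeneity in $\lambda$, its coefficients obey
\begin{equation}
L^{-1}\sum_{m,\,|G|=k}|c_{m,G}|\lambda^Ge^{2|X|}\le g\Big(\frac{c_0}{g}\sum_r\lambda_r\Big)^k
\label{graph}
\end{equation}
for all $\lambda$. The same choice of $\kappa(s)$ makes $\sum|c_{m,G}|\lambda^Ge^{\kappa|X|}$ non-increasing for the flowing operator $\sigma_0^z$.

From now on $H=2gN+V$ and $\sigma^z_x$ denote the transformed operators. Let $r_m$ be the length of the shortest interval containing $X$. Taking $\lambda_r=(1+r)^aJ_r$ gives, for large $g$,
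\begin{equation}
L^{-1}\sum_m|c_m|\,e^{2|X|}r_m^a\le c_1 .
\label{decay}
\end{equation}
The expansion of $\sigma_0^z$ obeys the same bound without $L^{-1}$, and with the site $0$ included in $r_m$. These bounds hold also for a slightly larger $a$. The coefficients therefore converge in this norm to those of the infinite chain, and we do not distinguish the two.

The terms of first order in the exchange are the hopping $-J_r$, and the rest contribute $O(1/g)$ to (\ref{decay}). So $H$ has three parts. The first is a one-body term $\sum h(x-y)b_x^\dagger b_y$, and $\epsilon_p$ is the Fourier transform of $h$. The second is a two-body interaction $W$ of order $1/g$. In the third, every term has at least three creators and three annihilators.

We next need {\em the form of $\epsilon_p$ near $p=0$}. We claim that, for $r\ne0$,
\begin{equation}
h(r)=-ZJ_{|r|}+\tilde h(r),\qquad Z=1+O(1/g),\qquad\sum_rr^2|\tilde h(r)|=O(1/g).
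\label{tail}
\end{equation}
In class (S) this is (\ref{graph}) with $\lambda_r=(1+r)^2J_r$. In class (P), consider the graphs with $k\ge2$ bonds which contribute to some $b_r^\dagger b_0$, and whose two longest bonds have lengths $r_1\ge r_2$. By (\ref{graph}) with $\lambda_r=J_r+\delta_{r,r_1}+\delta_{r,r_2}$, their total absolute weight is at most $B_kJ_{r_1}J_{r_2}$, where $\sum_{k\geq2}k^2B_k=O(1/g)$. Call a graph stretched if $r_1>2kr_2$ and removal of the longest bond separates $0$ from $r$. The other graphs have $|r|\le3kr_2$. Their contribution to $\sum r^2|\tilde h|$ is at most $9k^2B_k(\sum rJ_r)^2$, which is finite as $\alpha>2$.

The stretched graphs fall into families, generated by varying $r_1>2kr_2$ and sliding the component containing $r$. The isomorphism class is constant within a family. A family therefore contributes $\zeta J_{r_1}$ at $r=\pm(r_1+s)$, with fixed $\zeta$, sign, and $|s|\le kr_2$. The sum of $|\zeta|$ over families with given $k,r_2$ is at most $B_kJ_{r_2}$. Replace this contribution by $\zeta J_{|r|}$ on the whole half line $\pm r>0$. The cost in $\sum r^2|\tilde h|$ is
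\[
\lesssim|\zeta|\Big(kr_2+kr_2\sum_{r>3kr_2}r^{1-\alpha}\Big)\lesssim|\zeta|\,kr_2 .
\]
Summing over $r_2$ and $k$, and using reflection symmetry, we obtain (\ref{tail}).

Thus $\epsilon''_p$ equals $2Z\sum r^2J_r\cos pr$ plus a continuous function of order $1/g$. For $0<s<1$, the sum $\sum r^{-s}\cos pr$ is asymptotic to $\Gamma(1-s)\sin(\pi s/2)|p|^{s-1}$ as $p\to0$~\cite{zyg}. For $s=1$ it is $-\ln|2\sin(p/2)|$. Hence $\epsilon_p''$ is asymptotic to a positive multiple of $\mu(|p|)$, where $\mu(k)=\ln(1/k)$ if $\alpha=3$ and $\mu(k)=k^{z-2}$ otherwise. Uniformly in large $g$, we have $\epsilon_p''\asymp\mu(|p|)$ near $0$, and $\epsilon_p-\Delta$ is bounded below by a positive constant away from $0$.

We now solve {\em the two-particle problem}, with all constants uniform in $g$. Fix a small $p_0>0$, and let $-p_0\le q<p\le p_0$. Put $K=p+q$, $k_0=(p-q)/2$, $u=v_p-v_q$, and
\[
\Omega(k)=\epsilon_{K/2+k}+\epsilon_{K/2-k}-\epsilon_p-\epsilon_q,\qquad0\le k\le\pi .
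\]
For small $k$ we have $\Omega'(k)=\int_{K/2-k}^{K/2+k}\epsilon''\asymp k\,\mu(|K|+k)$. For the remaining $k$, $\Omega$ is bounded below by a positive constant. So $k_0$ is the only zero of $\Omega$, and $u=\Omega'(k_0)\gtrsim k_0$. Now use $\mu(\lambda k)\gtrsim\lambda^{a-2}\mu(k)$ for $\lambda\ge1$. For $k\le2k_0$ it gives $|\Omega'(k)-u|\lesssim u(|k-k_0|/k_0)^{a-1}$ and $\Omega'(k)\gtrsim uk/k_0$. For small $k\ge k_0$ it gives $\Omega'(k)\gtrsim u(k/k_0)^{a-1}$. Integrating,
\begin{equation}
\left|\frac1{\Omega(k)}-\frac1{u(k-k_0)}\right|\lesssim\frac{|k-k_0|^{a-2}}{u\,k_0^{a-1}}\quad(k\le2k_0),
\qquad
\Omega(k)\gtrsim k^2+uk_0\Big(\frac{k}{k_0}\Big)^a\quad(k\ge2k_0).
\label{Om}
\end{equation}

Write $[\phi]=\pi^{-1}\int_0^\pi dk\,\phi(k)/(\Omega(k)-i0)$. The free Green function of the relative coordinate is ${\cal G}(r)=[\cos kr]$, and
\begin{equation}
{\cal G}(0)=\frac{\Lambda+i}{u},\qquad\Lambda(p,q)=\frac u\pi\,{\rm P}\!\int_0^\pi\frac{dk}{\Omega(k)} .
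\label{Lam}
\end{equation}
Also ${\cal G}(r)=(i/u)e^{ik_0r}+O(k_0^{-O(1)}r^{-\gamma})$ for $r\ge1$. Indeed, the first term is the transform of $\sin k_0/[u(\cos k_0-\cos k-i0)]$. Up to powers of $k_0$, the difference of the two integrands is $O(|k-k_0|^{a-2})$ and its derivative is $O(|k-k_0|^{-2})$. Integration by parts outside $|k-k_0|<r^{-1/2}$ gives the error term.

Consider states $e^{iK(x_1+x_2)/2}\psi(r)$ with $r=x_2-x_1\ge1$, and let $\phi_r=1-\cos kr$. With the hard core alone, the scattering state and the Green function are
\begin{align*}
\psi_0(r)&=2\cos k_0r-2\frac{{\cal G}(r)}{{\cal G}(0)}=2\frac{[\phi_r]}{[1]}-2\phi_r(k_0),\\
{\cal G}_0(r,r')&={\cal G}(r-r')+{\cal G}(r+r')-2\frac{{\cal G}(r){\cal G}(r')}{{\cal G}(0)}=2[\phi_r\phi_{r'}]-2\frac{[\phi_r][\phi_{r'}]}{[1]} .
\end{align*}
We have $\phi_r(0)=0$ and $|\phi_r(k)-\phi_r(k')|\le2(r|k-k'|)^{a/2}$. So (\ref{Om}) gives
\[
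|[\phi_r\phi_{r'}]|\lesssim(rr')^{a/2}\Big(\frac{k_0^a}u+\int_0^\pi k^{a-2}dk\Big)\lesssim(rr')^{a/2},
\qquad
|[\phi_r]|\lesssim r^{a/2}\Big(\frac{k_0^{a/2}}u+\int_{2k_0}^\pi\frac{k^{a/2}dk}{\Omega}\Big)\lesssim r^{a/2}u^{\gamma-1/2}.
\]
In the last step we split the integral at $k=u^{1/4}$, and below that point used the Schwarz inequality and $\int_{2k_0}^\pi dk/\Omega\lesssim1/u$. Since $|[1]|\ge1/u$, it follows that $|{\cal G}_0(r,r')|\lesssim(rr')^{a/2}$ and $|\psi_0(r)|\lesssim r^{a/2}u^{1/2+\gamma}$.

At momentum $K$ the interaction obeys $\sum_{r,r'}|W(r,r')|(rr')^{a/2}\lesssim1/g$. The equation $\psi=\psi_0-{\cal G}_0W\psi$ is therefore a contraction in the norm $\sup_r|\psi(r)|r^{-a/2}$, uniformly down to threshold. The large $r$ form of ${\cal G}$ shows that ${\cal G}_0(r,r')=(i/u)e^{ik_0r}\psi_0(r')+O(k_0^{-O(1)}(r'/r)^\gamma)$. Hence the exact scattering state is
\begin{equation}
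\psi(r)=e^{-ik_0r}+S(p,q)e^{ik_0r}+\chi(r),\qquad|\chi(r)|\lesssim k_0^{-O(1)}r^{-\gamma},
\label{psi}
\end{equation}
with
\begin{equation}
S(p,q)=\frac{\Lambda-i}{\Lambda+i}-\frac iu\sum_r\psi_0(r)(W\psi)(r)=\frac{\Lambda-i}{\Lambda+i}+O(u^{2\gamma}/g).
\label{S}
\end{equation}
We set $S(q,p)=S(p,q)$.

Now we turn to {\em the thermal state} $\varrho=e^{-H/T}/{\rm Tr}\,e^{-H/T}$. We fix, in this order, a small $\eta>0$ depending on $a$, then $g\ge g_0$, then a small $\delta<\eta/10$. We call an error {\em negligible} if it is $O(\rho^{\gamma-O(\eta)})$. We call it {\em small} if it is $O(\rho^{\gamma'-O(\delta)})$ for some $\gamma'>0$ independent of $\delta$. Negligible errors are small, and small errors are $O(\rho^\delta)$.

Let $\bar\rho=\rho^{1-\eta/10}$. For large $g_0$,
\begin{equation}
\langle n_x\rangle\le\bar\rho,\qquad\langle n_xn_y\rangle\le\bar\rho^2\quad(x\ne y).
\label{dens}
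\end{equation}
This follows from the standard energy--entropy argument~\cite{eeb}. For $j=1,2$, choose $O=b_B$ with $|B|=j$ so as to maximize $M_j=\langle O^\dagger O\rangle$. The commutator $[V,O]$ kills all states with fewer than $j$ particles, so each of its monomials has at least $j$ annihilators. By (\ref{decay}) and the Schwarz inequality, $\langle O^\dagger[H,O]\rangle\le-j(2g-c_1)M_j$. The left side is the first moment of the spectral measure of $O$, whose mass is $M_j$. The integral of $e^{-\omega/T}$ against this measure is $\langle OO^\dagger\rangle\le1$. Jensen's inequality gives $M_j\le e^{-j(2g-c_1)/T}$, and hence (\ref{dens}).

Divide the ring into boxes of length $w=\lceil\rho^{-1+2\eta}\rceil$, and set $\ell=w\lceil\rho^{-2\eta-\delta}\rceil$. Let $I$ consist of five consecutive windows of length $\ell$, with $f$ on the middle one. In box $j$ use the orthonormal packets $e_{j,q}=w^{-1/2}e^{iqx}$, with $q\in\vartheta_j+2\pi\mathbb Z/w$. The offsets $\vartheta_j$ are arbitrary in $I$ and are repeated periodically. Let $H_0$ be a sum over boxes, which gives energy $0$ to an empty box, $\epsilon_q$ to $e_{j,q}$, and $2gN_j$ to a box with $N_j\ge2$ particles. Its Gibbs state $\varrho_0$ is a product over boxes, and describes a classical gas of packets. A bounded number of leftover sites has no effect as $L\to\infty$.

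In both $\varrho$ and $\varrho_0$, the expectation of $H-H_0$ per site is $O(\bar\rho/w+w\bar\rho^2)$. The first term comes from hopping across or around the ends of a box, since $\sum|rh(r)|<\infty$. The second comes from multiply occupied boxes and from the interactions, by (\ref{dens}). The relative entropies obey
\[
S(\varrho|\varrho_0)+S(\varrho_0|\varrho)=T^{-1}\,{\rm Tr}\,(\varrho-\varrho_0)(H_0-H).
\]
Relative entropy with respect to a product state is superadditive, and $\|\varrho-\varrho_0\|_1^2\le2S(\varrho|\varrho_0)$ in the trace norm~\cite{op}. By translation invariance, the restrictions to $I$ therefore satisfy
\begin{equation}
\|\varrho^I-\varrho_0^I\|_1\lesssim(\ell w\bar\rho^2/T)^{1/2}\lesssim\rho^{4\eta/5}.
\label{trace}
\end{equation}

Let $N_c$ count the particles in the three central windows, and let $\Pi$ project on $N_c\le n_*=\rho^{-2\delta}$. In $\varrho_0$, some box of $I$ is multiply occupied with probability $O(\ell w\bar\rho^2)$. The number of occupied boxes is a sum of independent Bernoulli variables of total mean $O(\rho^{-\delta})$. So (\ref{trace}) gives $\langle1-\Pi\rangle\lesssim\rho^{4\eta/5}$, and by (\ref{dens})
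\begin{equation}
\langle(N_c+1)(1-\Pi)\rangle\lesssim\ell\bar\rho\,\rho^{2\eta/5},
\label{trunc}
\end{equation}
which is small.

These estimates allow us to {\em replace $\sigma^z$ by a creation operator}. Use the norm $\|O\|_T=\langle O^\dagger O\rangle^{1/2}$, for which ${\cal L}=[H,\cdot\,]$ is self-adjoint. Let ${\cal P}$ project on $|{\cal L}|\le3g$. For a monomial $m$ with odd $q_m$, put $m[f]=\sum_xf(x)m_x$, where $m_x$ is its translate by $x$. If $m$ contains an annihilator, then
\begin{equation}
\|m[f]\|_T\le\varepsilon\,e^{|X|},\qquad\varepsilon\ \text{small}.
\label{ann}
\end{equation}
For $m=b$, we have $m[f]^\dagger m[f]\le N_c$. So (\ref{trace}) and (\ref{trunc}) let us compute in $\varrho_0$, where different boxes are uncorrelated and the result is $O(w\bar\rho)$. For $|A|+|B|\ge3$, at most $|X|^2$ values of $x-y$ make $m_x$ and $m_y$ overlap, and then $|\langle m_x^\dagger m_y\rangle|\le\bar\rho$. For the others this expectation is at most $\bar\rho^2$. Thus $\|m[f]\|_T^2\le|X|^2\bar\rho+\ell\bar\rho^2$.

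For the pure creation terms, let $M_*$ be the maximum of $e^{-|A|}\|{\cal P}b_A^\dagger[f]\|_T$ over odd $|A|\ge3$. We have ${\cal L}b_A^\dagger=2g|A|b_A^\dagger+[V,b_A^\dagger]$. Each monomial of the commutator contains an annihilator or at least three creators. The sum of their coefficients, weighted by $e^{|X|}$, is at most $c_1|A|e^{|A|}$. Hence
\[
(2|A|-3)\,g\,\|{\cal P}b_A^\dagger[f]\|_T\le c_1|A|e^{|A|}(M_*+\varepsilon),
\]
and $M_*\le\varepsilon$ for $g\ge2c_1$.

The single creators in $\sigma[f]$ add up to $D(p)^{1/2}b^\dagger[f]$, up to a phase and an edge term of norm $O(\ell^{-1/2})$. The pure creation part of $[H,b_x^\dagger]$ is $\sum_yh(y-x)b_y^\dagger$. So (\ref{ann}) shows that $({\cal L}-\epsilon_p)b^\dagger[f]$ is small, and then so is $(1-{\cal P})b^\dagger[f]$. Consequently
\begin{equation}
C(p,t)=D(p)\left\langle e^{iHt}(b^\dagger[f])^\dagger e^{-iHt}\,b^\dagger[f]\right\rangle+\text{small}.
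\label{red}
\end{equation}

The dynamics is controlled by showing that {\em an empty region decouples its two sides}. We first show that it stays empty, adapting to the energy density the moving cutoffs of Refs.~\cite{astlo}. Let $\Psi$ be any vector, possibly entangled with an auxiliary system. Put $\Psi_t=e^{-iHt}\Psi$, $\nu_t(x)=\|b_x\Psi_t\|^2$ and $\nu_t[F]=\sum_xF(x)\nu_t(x)$. For $F\ge0$, obtain $H_F$ from $H$ by multiplying each monomial by the mean $F_m$ of $F$ on its support.

Every monomial of $H$ has a creator and an annihilator. The expectation of $m$, or of $mm'$, is therefore bounded by the sum of $\nu_t$ over its support. Also $[H,H_F]=\frac12\sum c_mc_{m'}(F_{m'}-F_m)[m,m']$, summed over the monomials of $H$. With (\ref{decay}) this gives
\begin{equation}
\big|\langle H_F\rangle_{\Psi_t}-2g\nu_t[F]\big|\le g\nu_t[F]+\nu_t[{\cal D}F],
\qquad
\big|\langle[H,H_F]\rangle_{\Psi_t}\big|\le\nu_t[{\cal D}F],
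\label{HF}
\end{equation}
where ${\cal D}F(x)=\sum_r\beta_r\max_{|y-x|\le r}|F(y)-F(x)|$, and the $\beta_r\ge0$ obey $\sum_rr^a\beta_r<\infty$.

Suppose that $\Psi$ has a void of large radius $d$, meaning that $\nu_0(x)=0$ for $|x|\le d$. Take $F_0=(1+|x|/d)^{-a}$ and $F_1=\varphi((|x|+vt)/d)$. Here $\varphi$ is smooth and decreasing, equal to $1$ below $3/4$ and to $0$ above $1$. For $0\le t\le d/2v$, Taylor's formula for the short jumps and $\sum_{r>R}\beta_r\lesssim R^{-a}$ for the long ones give
\[
{\cal D}F_0\lesssim F_0/d,\qquad{\cal D}F_1\lesssim|F_1'|+d^{-a}F_0,\qquad{\cal D}|F_1'|\lesssim d^{-2}F_0 .
\]
By the first bound, $\langle H_{F_0}\rangle_{\Psi_t}\asymp\nu_t[F_0]$, and Gronwall's inequality gives $\nu_t[F_0]\lesssim\nu_0[F_0]$. Next, $\partial_tF_1=-v|F_1'|$. Choose the constant $v\ge\max|v_q|$ so large that the resulting term $-gv\,\nu_t[|F_1'|]$ dominates the $|F_1'|$ term from the commutator. Then $d\langle H_{F_1}\rangle_{\Psi_t}/dt\lesssim d^{-a}\nu_0[F_0]$. Since $\nu_0[F_1]=0$, (\ref{HF}) yields
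\begin{equation}
\sum_{|x|\le d/4}\nu_t(x)\lesssim d^{1-a}\nu_0[F_0],\qquad0\le t\le d/2v .
\label{void}
\end{equation}

Now let $\Psi$ have several disjoint voids of radius $d$, and cut the ring at their centers into arcs. Take one copy of the whole ring for each arc. Let ${\cal J}$ project each copy on the vacuum outside its own arc, and join the arcs into one ring. Thus $\Xi={\cal J}^\dagger\Psi$ places the contents of each arc in an otherwise empty ring. Let $\Xi_t$ be its evolution, with $H$ acting on every copy. We claim that
\begin{equation}
\|\Psi_t-{\cal J}\Xi_t\|^2\lesssim d^{1-a}\sum_{\rm voids}\nu_0[F_0],\qquad0\le t\le d/2v,
\label{cluster}
\end{equation}
where $F_0$ is centered on each void in turn.

To prove this, differentiate the overlap of $\Psi_t$ with ${\cal J}\Xi_t$. A monomial contributes through $m{\cal J}-{\cal J}\sum_im^{(i)}$, where $i$ labels the copies. Now ${\cal J}m^{(i)}$ equals $b_A^\dagger{\cal J}b_B^{(i)}$ if $A$ lies in arc $i$, and vanishes otherwise. The contribution is therefore zero unless $m$ straddles a cut. In that case it is at most $|c_m|(\nu_t(x)+\nu_t(y))$, with $x\in A$ and $y\in B$. Here $\nu_t$ includes the densities of all the copies, which also obey (\ref{void}).

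The vectors $\Psi_t$ and $\Xi_t$ do not change if each cut is displaced by up to $d/8$. Averaged over these displacements, the bound on the derivative is, for each void,
\[
\lesssim d^{-1}\sum_{|x|\le d/4}\nu_t(x)+d^{-a}\nu_t[F_0]\lesssim d^{-a}\nu_0[F_0].
\]
Integrating, and using $\|{\cal J}\|=1$, we get (\ref{cluster}) for some position of the cuts. By (\ref{void}), moving them back to the centers costs an error of the same order.

We can now follow {\em the motion of the packets}. Let $e^t_{j,q}$ be the function $w^{-1/2}e^{iqx-i\epsilon_qt}$ on box $j$ displaced by $\lfloor v_qt\rfloor$. Consider two packets with $-p_0\le q<p\le p_0$ and $p-q\ge\rho^\eta$. Suppose they are disjoint at both ends of a time interval of length at most $1/\rho$. We claim that, with negligible error, they move rigidly, and acquire the factor $S(p,q)$ if they exchange order.

Smooth the edges of each packet over a fraction $\theta$ of its width, at a cost $O(\theta^{1/2})$ in norm. Let $G_1(x_1,x_2)$ be the product of the moving envelopes, with $x_1$ in the packet $p$, and let $G_2(x_1,x_2)=G_1(x_2,x_1)$. Put $E=\epsilon_p+\epsilon_q$, $\xi_1=e^{ipx_1+iqx_2}$, $\xi_2=e^{iqx_1+ipx_2}$ and $\tilde\chi=e^{iK(x_1+x_2)/2}\chi(r)$. On $x_1<x_2$ we use the trial state $e^{-iEt}\Upsilon$, with
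\[
\Upsilon=G_1(\xi_1+\tilde\chi)+SG_2\xi_2 .
\]
Because (\ref{psi}) is an exact solution, at ${\bf x}=(x_1,x_2)$ we have
\[
(H-E)\Upsilon({\bf x})=\sum_{\bf y}(H-E)_{\bf xy}\Big\{\big(G_1({\bf y})-G_1({\bf x})\big)(\xi_1+\tilde\chi)({\bf y})+S\big(G_2({\bf y})-G_1({\bf x})\big)\xi_2({\bf y})\Big\}.
\]
Split $H_{\bf xy}$ into free hopping on the whole plane and a remainder $H'$, extending $\tilde\chi$ by zero. The remainder consists of $W$, minus the hops onto or across the other particle. By (\ref{decay}), $\sum_{\bf y}|H'_{\bf xy}|(r+|{\bf x}-{\bf y}|)\lesssim r^{1-a}$. As $G_1=G_2$ on the diagonal, $H'$ contributes one gradient of the envelope times $r^{1-a}$.

In the free part, $\xi_2$ is itself a solution, so $G_1({\bf x})$ may be changed to $G_2({\bf x})$ in the last term. The first order Taylor terms which multiply $\xi_1$ and $\xi_2$ then cancel against $i\partial_tG_{1,2}$. The residual of the Schr\"odinger equation is thus
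\[
\lesssim k_0^{-O(1)}\theta^{-2}w^{-2}\left(r^{-\gamma}+w^{1-a}\right)
\]
at each point. We use this on the $O(w^2)$ points within distance $w$ of the envelopes. The other points are reached only by jumps longer than $w$, whose operator norm is $O(w^{-a})$. So the residual has norm $O(k_0^{-O(1)}\theta^{-2}w^{-1-\gamma})$. Taking $\theta=w^{-\gamma/4}$ and integrating over time proves the claim, since $G_1\tilde\chi$ is negligible in norm. The same argument shows that a single packet moves rigidly. Letting $w\to\infty$ at fixed $p,q$, with times of order $w$, unitarity gives $|S|=1$.

For the rest of the derivation set
\begin{equation}
d=\frac{\delta}{8\rho}\ln\frac1\rho,\qquad0\le t\le\frac d{2v}.
\label{dt}
\end{equation}
Divide $[0,t]$ into $M=\lceil\rho^{-\eta}\rceil$ equal steps, and put $d'=d/M\gg w$. Call a configuration of packets {\em good} if it meets three conditions. It has at most $n_*$ packets, and at most one in each box. Its momenta lie in $[-p_0,p_0]$ and differ by at least $\rho^\eta$. Finally, at the endpoints of all steps, no two centers lie within $2w$ and no three lie within $6d'$.

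During each step, apply (\ref{cluster}) with a void of radius $d'$ between all neighbors more than $3d'$ apart. Each arc then holds at most two packets, whose motion we have just found. There are only $\rho^{-O(\eta)}$ arcs and steps. So a good configuration, placed in an otherwise empty ring, moves rigidly and acquires one factor $S$ for each crossing of two center lines, with negligible error.

Almost all configurations are good. We average all remaining estimates over independent, uniform offsets $\vartheta_j$. In $\varrho_0$, each box then independently holds a single packet with momentum in $dq$ with probability
\begin{equation}
(1+O(w\rho))\,w\,e^{-\epsilon_q/T}dq/2\pi .
\label{prob}
\end{equation}
Multiple occupancy and an excess of packets were bounded above. In $I$, a close pair occurs with probability $O(M\rho^2\ell w)$, and a close triple with probability $O(M\rho^3\ell d'^2)$. Two close momenta occur with probability $O((\rho\ell)^2\rho^\eta/T)$. A momentum beyond $p_0$ occurs with probability $O(\rho\ell\,e^{-c/T})$, for some $c>0$. All of these are small. They remain small when a packet $e_{j,p}$ with $|p|\le p_0$ is added in any given box.

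It remains to {\em combine these results}. Below, $j$ runs over the boxes of the middle window. Let $\Theta_j$ be the following operator, diagonal in the packet basis. It vanishes if box $j$ is occupied. Otherwise it is the product of $S(p,q)$ over those singly occupied boxes, with $|q|\le p_0$, whose center lines cross that of $e_{j,p}$ during $[0,t]$. Define
\[
B=(w/\ell)^{1/2}\sum_jb^\dagger[e^t_{j,p}],\qquad Y=(w/\ell)^{1/2}\sum_jb^\dagger[e_{j,p}]\,\Theta_j^\dagger .
\]
Up to a phase, $B$ is a translate of $b^\dagger[f]$. Both operators act in the three central windows. Both $B^\dagger B$ and $Y^\dagger Y$ are at most $N_c+1$; for $Y$ this holds because at most $N_c+1$ values of $j$ can lead to a given final occupation of the boxes. We claim that
\begin{equation}
\|e^{iHt}Be^{-iHt}-Y\|_T\quad\text{is small}.
\label{string}
\end{equation}
By (\ref{trunc}), it suffices to bound the Hilbert--Schmidt norm of ${\cal E}\varrho^{1/2}$, where ${\cal E}=e^{-iHt}Y\Pi-B\Pi e^{-iHt}$. Note that $\|{\cal E}\|^2\lesssim n_*$.

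Divide the two outermost windows into segments of whole boxes, with lengths between $5d/2$ and $3d$. In $\varrho_0$ each segment is empty with probability at least $e^{-6\rho d}=\rho^{3\delta/4}$. There are of order $\rho^{-\delta}/\ln(1/\rho)$ independent segments on each side. With (\ref{trace}), it follows that both windows contain an empty segment, except with small probability in $\varrho$. Let $P$ project on a given position of the first empty segment in each window. These projectors are mutually orthogonal and number at most $\rho^{-2\delta}$, so we may bound each ${\cal E}P\varrho^{1/2}$ separately.

The vectors $P\varrho^{1/2}$ and $Y\Pi P\varrho^{1/2}$ have two voids of radius $d$, and $\nu_0[F_0]\le\rho^{-O(\eta)}$ by (\ref{dens}). Applying (\ref{cluster}) to both, we find
\[
{\cal E}P\varrho^{1/2}={\cal J}({\cal E}\otimes e^{-iHt}){\cal J}^\dagger P\varrho^{1/2}+\text{negligible},
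\]
where ${\cal E}$ now acts on the copy of the inner arc. The squared norm of the first term is at most $\langle POP\rangle$. Here $O$ is ${\cal E}^\dagger{\cal E}$ compressed to the states which are empty outside the inner arc, and regarded as an operator on that arc. As $POP$ acts within $I$, (\ref{trace}) allows us to evaluate it in $\varrho_0$.

We are left with the mean of $\|{\cal E}|{\cal C}\rangle\|^2$ over packet configurations ${\cal C}$ in an otherwise empty ring. Bad configurations contribute a small amount. For good ${\cal C}$, consider those $j$ for which ${\cal C}$ stays good when $e_{j,p}$ is added. The crossings of the added packet produce exactly the phase $\Theta_j$, which cancels the $\Theta_j^\dagger$ in $Y$. Each of these $\rho^{-O(\eta)}$ terms in ${\cal E}|{\cal C}\rangle$ is therefore negligible. If the other $j$ form a fraction $s$ of the boxes, they contribute at most $2((n_*+1)s)^{1/2}$ in norm. The mean of $s$ is small, and this proves (\ref{string}).

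By (\ref{trace}), (\ref{trunc}) and (\ref{string}), the correlator in (\ref{red}) equals ${\rm Tr}\,\varrho_0\Pi Y^\dagger B\Pi$ up to a small error. In a diagonal matrix element, the particle must be removed from the box in which it was created. The result is $e^{-i\epsilon_pt}$ times the mean of $\Theta_j$, apart from a small error and a fraction $O(d/\ell)$ of boxes at the edges. This mean factorizes over boxes. For given $q$, the number of boxes whose center lines cross that of $e_{j,p}$ is $|v_p-v_q|t/w+O(1)$. So (\ref{prob}) gives the mean as $\exp[-\Gamma_pt+O(w\rho(1+\rho t))]$, with $\Gamma_p$ defined below.

Since $\ln(1/\rho)\ge\Delta/T$ in (\ref{dt}), we have proved our first main result. {\em For exchange in class (S) or (P) there are $g_0,p_0>0$ with the following property. For every $g\ge g_0$ and every sufficiently small $\delta>0$ there is $c>0$ such that, as $T\to0$,}
\begin{equation}
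C(p,t)=D(p)\,e^{-i\epsilon_pt-\Gamma_pt}+O(e^{-c/T}),\qquad
\Gamma_p=\int_{-p_0}^{p_0}\frac{dq}{2\pi}\,e^{-\epsilon_q/T}|v_p-v_q|\,\big(1-S(p,q)\big),
\label{main}
\end{equation}
{\em uniformly for $|p|\le p_0$, for $0\le t\le c/(T\rho)$, and for all $L$ beyond some $L_0(T)$.}

Now we turn to {\em the scaling limit}. Define the thermal momentum by $\epsilon_{p_T}-\Delta=T$, and put $(p,q)=p_T(P,Q)$. We have $T\rho\tau\asymp p_T\to0$, so (\ref{main}) covers every fixed multiple of $\tau$. The small $p$ form of $\epsilon''_p$ gives $(\epsilon_q-\Delta)/T\to|Q|^z$, and
\[
\frac{p_T}{T}|v_p-v_q|\to U(P,Q)=z\left|{\rm sgn}(P)|P|^{z-1}-{\rm sgn}(Q)|Q|^{z-1}\right| .
\]
The bounds (\ref{Om}) justify taking the limit inside (\ref{Lam}). For $P\ne Q$, $\Lambda$ tends to
\begin{equation}
\Lambda_z(P,Q)=\frac{U(P,Q)}{2\pi}\,{\rm P}\!\int_{-\infty}^\infty\frac{dk}{|k|^z+|P+Q-k|^z-|P|^z-|Q|^z}.
\label{Lz}
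\end{equation}
By (\ref{S}), the interaction $W$ drops out and $1-S\to2/(1-i\Lambda_z)$. Convexity of $\epsilon_q$ bounds the rescaled integrand of (\ref{main}) by a multiple of $(1+|Q|)e^{-|Q|}$. We obtain our second main result: {\em for fixed $P$ and $\bar t\ge0$, with $p=Pp_T$ and $t=\bar t\tau$,}
\begin{equation}
\lim_{T\to0}e^{i\epsilon_pt}C(p,t)=D(0)\,e^{-\bar t\,\Phi_z(P)},\qquad
\Phi_z(P)=\frac12\int_{-\infty}^\infty dQ\,\frac{e^{-|Q|^z}\,U(P,Q)}{1-i\Lambda_z(P,Q)} .
\label{scal}
\end{equation}
By the continuity theorem for Fourier transforms, the line converges weakly to a Lorentzian in $(\omega-\epsilon_p)\tau$, with half width ${\rm Re}\,\Phi_z$ and center ${\rm Im}\,\Phi_z$.

For $z=2$ the denominator in (\ref{Lz}) is $2(k-P)(k-Q)$, and the principal value vanishes. Then $\Phi_2(P)=e^{-P^2}+\sqrt\pi\,P\,{\rm erf}P$. This is the scaling function of Ref.~\cite{sy}, which is thereby proved for the short-range chains considered here, and extended to all power laws with $\alpha\ge3$.

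For $2<\alpha<3$ the $S$-matrix does not tend to $-1$. At zero total momentum, (\ref{Lz}) gives $\Lambda_z(P,-P)=-\cot(\pi/z)$, or $S=e^{2\pi i/z}$. A threshold phase of this kind was found by Wang {\em et al.}~\cite{wang} for one particle with a power law dispersion, and related two-magnon problems have been studied in long-range chains~\cite{magnon}. As there is no Galilean invariance, the relaxation requires the whole function (\ref{Lz}). At the gap, $\Lambda_z(0,Q)$ is independent of $Q$, and
\begin{equation}
\Gamma_0\simeq\frac{2T}{\pi}\,\frac{e^{-\Delta/T}}{1-i\Lambda_z^*},\qquad
\Lambda_z^*=\frac z{2\pi}\,{\rm P}\!\int_{-\infty}^\infty\frac{dk}{|k|^z+|1-k|^z-1}.
\label{gap}
\end{equation}

The number $\Lambda^*_z$ is strictly negative for $1<z<2$. To see this, let $y=1-x$, and map the three ranges of $k$ to $0<x<1$ by $k=1/x$, $k=1-1/y$ and $k=x$. These maps respect the principal values. Write $x^z=x^2+xy(s+\zeta)$ and $y^z=y^2+xy(s-\zeta)$. Since $x^2<x^z<x$, and likewise for $y$, we have $|\zeta|<s<1$. The integrand becomes
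\[
\frac{x^{z-2}}{1+y^z-x^z}+\frac{y^{z-2}}{1+x^z-y^z}-\frac1{1-x^z-y^z}
=-\frac{s^2\{1+(y-x)\zeta\}-\zeta^2\{xy+(1-s)(x^2+y^2)\}}{2xy(1-s)(1-x\zeta)(1+y\zeta)} .
\]
The denominator is positive. The numerator is at least $s^2\{xy+s(x^2+y^2-|x-y|)\}$, which is positive because $|x-y|=|x^2-y^2|$.

The line at the gap is therefore narrower than (\ref{syR}) predicts, by the universal factor $1/(1+\Lambda_z^{*2})$. It is also displaced {\em below} $\Delta$, by $|\Lambda_z^*|$ times its half width, even though the interaction responsible is a hard core. For $\alpha=5/2$ the integral is elementary (put $k=\cos^2\theta$ or $\cosh^2\theta$), and $\Lambda^*_{3/2}\simeq-0.24$. At every $P\ne0$ the damping is again strictly slower than in (\ref{syR}), because $\Lambda_z\ne0$ near $Q=-P$.

Outside the scaling limit, (\ref{main}) corrects (\ref{syR}) even for finite-range exchange. Take $J_1,J_2>0$ and no other couplings. As $g\to\infty$, $\Omega$ becomes a quadratic polynomial in $\cos k$, and partial fractions give
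\[
\Lambda(p,0)\to\frac{2J_2\cos p\,\sin(|p|/2)}{\left[(J_1+2J_2\cos p)^2\cos^2(p/2)-4J_2^2\cos^2p\right]^{1/2}} .
\]
At fixed small $p\ne0$, the ratio of $\Gamma_p$ to the rate in (\ref{syR}) approaches $1/(1-i\Lambda(p,0))$ as $T\to0$ and then $g\to\infty$. The approximation $S=-1$ thus misses a shift and a narrowing which are of the same order in $T$ as the width. Both vanish at the integrable point $J_2=0$, as they should.

Before concluding, we note the limits of what has been shown. The proof needs $g\ge g_0$, because the quasiparticles are constructed by a convergent expansion in $1/g$. We expect (\ref{main}) and (\ref{scal}) to hold throughout the paramagnetic phase in the absence of a threshold resonance, but have not proved this. Our statements concern the correlator at momenta $|p|\le p_0$, with the exponentially fine resolution $1/\ell$; they are not pointwise estimates in $x$. The condition $\alpha>2$ is essential to the method, since it bounds the particle velocity and allows an empty region to decouple its two sides. Slower power laws, and dimensions greater than one, will require a different argument.

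\end{document}
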